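\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ul}{\underline}
\newcommand{\starsum}{\sideset{}{^*}\sum}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\hgt}{ht}
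\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Kl}{Kl}

\begin{document}
\title{The Hasse principle for quartic hypersurfaces over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Over every number field, smooth projective quartic hypersurfaces of dimension at
least $21$ are shown to satisfy the Hasse principle and weak approximation.
\end{abstract}
\maketitle

\section{Introduction}

Let $\KK$ be a number field and let $X\subset\PP^{n-1}_\KK$ be cut out by a
quartic form $F$. Write $X_{\mathrm{ns}}$ for the non-singular locus and
$\sigma=\dim\Sing(X)$, so that $\sigma=-1$ when $X$ is smooth. The \emph{Hasse
principle} for $X_{\mathrm{ns}}$ asserts that it has a $\KK$-point whenever it has
a point over every completion $\KK_v$. \emph{Weak approximation} asserts that
$X_{\mathrm{ns}}(\KK)$ is dense in $\prod_vX_{\mathrm{ns}}(\KK_v)$. For smooth
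$X$, both are expected to hold once $n\geq5$.

Over $\QQ$, Birch \cite{Bi} proved the Hasse principle for $n-\sigma\geq50$. The
number $50$ was lowered to $42$ by Browning and Heath-Brown \cite{BHB}, to $41$ by
Hanselmann \cite{Ha}, to $31$ by Marmon and Vishe \cite{MV}, and recently to $30$
by Diao and Wurzinger \cite{DW}. Skinner \cite{Sk} extended Birch's theorem to all
number fields (see also \cite{FM}). Marmon and Vishe suggested that their method
should extend as well, but to our knowledge Skinner's condition $n-\sigma\geq50$
has remained the best one for quartics over a general $\KK$.

Our result improves on both records. Let $N(X,P)$ be the number of points of
$X(\KK)$ whose height $\prod_v\max_i|x_i|_v$ is at most $P$.

\begin{theorem}\label{thm:main}
Let $\KK$ be any number field and let $X\subset\PP^{n-1}_\KK$ be a quartic
hypersurface with
\[
n-\dim\Sing(X)\geq24.
\]
Suppose that $X_{\mathrm{ns}}(\KK_v)\neq\emptyset$ for every place $v$. Then
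$X_{\mathrm{ns}}$ satisfies weak approximation, and $N(X,P)\gg P^{n-4}$ for all
sufficiently large $P$.
\end{theorem}

For non-singular forms this asks for $23$ variables, in place of $49$ over a
general number field and $29$ over $\QQ$. It is still far from the conjectured
range. The obstacle to reaching $22$ variables is described at the end of the
paper.

\subsection{Key ideas}
We describe the argument for $\KK=\QQ$. Let $S(\alpha)$ be the exponential sum
attached to $F$ over a box of side $P$, normalised to have trivial bound $O(1)$.
Suppose that $\alpha=b/(kr)+O(P^{-4})$, with $k$ of size $P/H$ and $r$ of size
$P^2/H^2$. Differencing along multiples of $k$, followed by Poisson summation
modulo $r$, bounds $S(\alpha)$ by about $H^{-n/2}$. This $q$-analogue of van der
Corput's method was applied to hypersurfaces by Heath-Brown \cite{HB94}, and to
quartic Weyl sums in \cite{HB24}. Diao and Wurzinger \cite{DW} brought it into
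Birch's problem, bounding the set of $\alpha$ that lack such an approximation by a
second moment. We go further in two ways.

First, we reach the fourth and sixth moments of the number of approximations. The
condition that $k$ divide a denominator is a congruence on a point of
$\PP^1(\KK)$ attached to $\alpha$, so a large sieve on $\PP^1(\KK)$ applies. Over
$\QQ$ the inequality we need is due to Young \cite{Yo}. In Section
\ref{sec:sieve} we prove it for all number fields.

Secondly, if $\alpha$ is very close to a fraction with prime denominator near
$P^{7/4}$, then it has no good approximation of the above shape, and direct Poisson
summation is also too weak. In Section \ref{sec:large} we cover these arcs by
overlapping ones with denominators $kr$, in the spirit of Jutila \cite{Ju}.
Membership of the original arcs becomes a smooth condition on $\bar b/(kr)$. This
permits a Kloosterman refinement, which we combine with differencing as in
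\cite{MV}, though our sums are twisted by Kloosterman sums. The error in the
covering is small in $L^2$, and is controlled by a mean square estimate for
$S(\alpha)$.

\section{Setup of the circle method}\label{sec:setup}

By Bertini's theorem we may choose coordinates so that
\[
F_0(x_1,\dots,x_{23})=F(x_1,\dots,x_{23},0,\dots,0)
\]
and $F_0(0,x_2,\dots,x_{23})$ are non-singular. Let $\Sigma$ be a finite set of
places containing the infinite places, the ramified places and those above $2$ and
$3$. We take it so large that the ring $\oo$ of $\Sigma$-integers is a principal
ideal domain containing the coefficients of $F$, and that both forms are
non-singular modulo every prime of $\oo$. It is enlarged once more, in terms of
$F_0$, in Lemma \ref{lem:shifts}.

\subsection{Notation}
Put $\VV=\prod_{v\in\Sigma}\KK_v$ and $|x|=\prod_{v\in\Sigma}|x|_v$, normalised so
that $|q|=\#(\oo/q\oo)$ for $0\neq q\in\oo$. Fix a character $e(\cdot)$ of $\VV$
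under which $\oo$ is its own annihilator, put $e_q(x)=e(x/q)$, and give $\VV/\oo$
measure $1$. A star on a sum restricts it to invertible residues.

For real $T>0$ let $\ul T\in\VV^\times$ have component $T^{1/[\KK:\QQ]}$ at the
infinite places and $1$ at the finite ones, so that $|\ul T|=T$. We write
$x\preceq T$ if $x/\ul T$ lies in a fixed compact subset of $\VV$, and
$x\approx T$ if it lies in a fixed compact subset of $\VV^\times$. For vectors this
applies to each coordinate. By the unit theorem, every $x\in\VV^\times$ has an
associate $\approx|x|$. Sums over moduli or primes run over one such generator for
each ideal, unless we say otherwise.

For $t\in\VV^\times$, a residue class modulo $q$ has $O(1+|t|/|q|)$ elements with
$(x-x_0)/t\preceq1$. Consequently a variety of dimension $s$ and bounded degree has
$O(T^s)$ points $x\preceq T$ over $\oo$, for $T\geq1$.

A \emph{weight} is a function on $\VV^m$ with support in a fixed compact set, with
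each derivative at the infinite places $O(1)$, and invariant under a fixed open
subgroup at the finite places. We fix a small $\ve>0$ and write $A\lesssim B$ for
$A\ll_\ve P^{O(\ve)}B$. Quantities that are $O_C(P^{-C})$ for all $C$ are called
negligible and are omitted. If $W$ is a weight and $\phi$ is periodic modulo $q$,
Poisson summation gives
\begin{equation}\label{eq:poisson}
\frac1{|t|^m}\sum_{x\in\oo^m}W\Big(\frac{x-x_0}t\Big)e(u.x)\phi(x)\ll
\frac1{|q|^m}\sum_{\substack{v\in\oo^m\\t(v/q-u)\preceq P^\ve}}
\Big|\sum_{x\bmod q}\phi(x)e_q(v.x)\Big|.
\end{equation}

For $\e\in\VV^2$ let $\|\e\|_v$ be the maximum norm if $v$ is finite, and the
Euclidean norm to the power $[\KK_v:\mathbb R]$ if $v$ is infinite. The
\emph{height} of $\e$ is $\|\e\|=\prod_v\|\e\|_v$. A \emph{lattice} is the
$\oo$-span of a basis $\e_1,\e_2$ of $\VV^2$, and its covolume is
$|\det(\e_1,\e_2)|$.

\begin{lemma}\label{lem:lattice}
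Let $\Lambda$ be a lattice of covolume $M$, and let $Y$ be the least height of a
non-zero vector in it.
\begin{enumerate}
\item Non-proportional vectors $\e,\e'\in\Lambda$ satisfy $\|\e\|\|\e'\|\geq M$.
\item We have $Y\ll M^{1/2}$, and there is a basis with $\e_1\preceq Y$,
$\e_2\preceq M/Y$ and $\det(\e_1,\e_2)\approx M$.
\item Up to units, there are $O(1+T^2/M)$ primitive vectors $\e\preceq T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Hadamard's inequality, and $Y\ll M^{1/2}$ is Minkowski's theorem. Take
$\e_1$ of height $Y$, scaled by a unit so that $\|\e_1/\ul Y\|_v\asymp1$ for all
$v$. Complete it to a basis of determinant $\approx M$, and reduce $\e_2$ modulo
$\oo\e_1$. This gives (2). If there are two non-proportional vectors $\preceq T$,
then $T\gg M/Y$. The coordinates of any such vector are $\preceq T/Y$ and
$\preceq TY/M$, and (3) follows.
\end{proof}

Put $N=P^4$. For $\alpha\in\VV/\oo$, let $\hgt_M(\alpha)$ be the least height of a
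non-zero vector in the lattice
\[
\Lambda_M(\alpha)=\{(q,\ul M(q\alpha-a)):a,q\in\oo\},
\]
which has covolume $M$. We write $\hgt=\hgt_N$, and note that
\begin{equation}\label{eq:compare}
\hgt_M(\alpha)\geq\min\{1,M/N\}\hgt(\alpha).
\end{equation}

\subsection{The asymptotic formula}
Fix a weight $W\geq0$ on $\VV^n$ such that $\nabla F$ is non-zero at each place of
$\Sigma$ throughout its support. Let
\[
N_W(F,P)=\sum_{x\in\oo^n,\ F(x)=0}W(x/\ul P).
\]

\begin{theorem}\label{thm:asymp}
If $n-\sigma\geq24$, then
$N_W(F,P)=\mathfrak S\mathfrak IP^{n-4}+O(P^{n-4-\delta})$ for some $\delta>0$.
The singular series $\mathfrak S$ is positive if
$X_{\mathrm{ns}}(\KK_v)\neq\emptyset$ for all $v\notin\Sigma$. The singular
integral $\mathfrak I$ is positive if $W$ is positive at some zero of $F$.
\end{theorem}

This implies Theorem \ref{thm:main}. For weak approximation we enlarge $\Sigma$
and let $W$ be supported near the prescribed local points. For the lower bound,
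note that the vectors counted represent points of height $O(P)$. One of these
points, of height $\asymp T$, accounts for $O(P/T)$ vectors. There are
$O(T^{n-4})$ such points, by Theorem \ref{thm:asymp} applied with a larger weight
to their primitive representatives. Hence, for a small constant $c$, the points of
height below $cP$ account for at most half of $N_W(F,P)$, and $\gg P^{n-4}$
distinct points occur.

Let $\chi$ be a smooth non-increasing function, equal to $1$ on $[0,1]$ and to $0$
on $[2,\infty)$. We separate the major arcs from the minor arcs by the function
$\chi(\hgt(\alpha)/P^{1/10})$.

\subsection{The minor arcs}
As in \cite{MV}, we reduce to inhomogeneous polynomials with non-singular leading
form. Fixing $x_{24},\dots,x_n\preceq P$ turns $F$ into a polynomial
$f\in\oo[x_1,\dots,x_{23}]$ with quartic part $F_0$, whose coefficients in degree
$i$ are $\preceq P^{4-i}$. For any such $f$ and any weight $W$ on $\VV^{23}$, put
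\[
S(\alpha)=P^{-23}\sum_{x\in\oo^{23}}W(x/\ul P)e(\alpha f(x)).
\]
Summing the next bound over the fixed variables shows that the minor arcs
contribute $O(P^{n-4-\delta})$ to $N_W(F,P)$.

\begin{proposition}\label{prop:minor}
There is $\delta>0$ such that, uniformly in $f$ and $W$,
\[
\int_{\VV/\oo}\big(1-\chi(\hgt(\alpha)/P^{1/10})\big)S(\alpha)\,d\alpha
\ll P^{-4-\delta}.
\]
\end{proposition}

\subsection{The major arcs}
We write a modulus as $q=q_1q_2q_3$, where the factors collect the prime powers
$p^j\,\|\,q$ with $j=1$, $j=2$ and $j\geq3$ respectively. Put
\[
S_{a,q}=|q|^{-n}\sum_{x\bmod q}e_q(aF(x)),\qquad
I(\xi)=\int_{\VV^n}W(x)e(\xi F(x))\,dx.
\]
On the major arcs $\alpha=a/q+\xi/\ul N$ with $|q|\,\|(1,\xi)\|\leq2P^{1/10}$, and
$a/q$ is unique. Apply Poisson summation modulo $q$. A non-zero coordinate of a
non-negligible frequency would have norm $\lesssim|q|\,\|(1,\xi)\|/P$, which is
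impossible. So the generating sum is $P^nS_{a,q}I(\xi)$.

The function $I$ is the Fourier transform of the density of $F_*(W\,dx)$, which is
smooth and compactly supported. It therefore decays rapidly, and
$\mathfrak I=\int I$ is the value of that density at $0$. Moreover,
\[
S_{a,q}\ll|q|^\ve|q_1q_2|^{-23/2}|q_3|^{-23/14}.
\]
To see this, fix $n-23$ variables, and use Lemma \ref{lem:prime} for $q_1q_2$ and
Lemma \ref{lem:weyl} with $P=|q_3|^2$ for $q_3$. Since $23/14>4/3$, the series
$\mathfrak S=\sum_q\sum_a^*S_{a,q}$ converges absolutely, with a power saving in
the tail. It is the product of the local densities, which are positive by Hensel's
lemma when there are non-singular local points. Thus the major arcs give the main
term in Theorem \ref{thm:asymp}.

It remains to prove Proposition \ref{prop:minor}. \emph{From now on $n=23$.}

\section{Van der Corput differencing}\label{sec:vdC}

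\subsection{Singular shifts}
For $h\in\oo^n$ put $G_h=h.\nabla F_0$. Let $s(h)$ and $s_p(h)$ be the dimensions
of the affine variety $\nabla G_h=0$ over $\KK$ and modulo $p$. Let $D_i(h)=0$ for
$i\leq s(h)$. For $i>s(h)$, let $D_i(h)$ be the product of the finitely many primes
with $s_p(h)\geq i$. The first bound below is a form of the one in
\cite[\S7]{BHB}.

\begin{lemma}\label{lem:shifts}
Let $1\leq H\leq P$, and let $d_1,\dots,d_n$ be square-free, of norm $P^{O(1)}$.
Then
\begin{align}
\#\{h\preceq H:d_i\mid D_i(h)\text{ for all }i\}&\lesssim\prod_i(1+H/|d_i|),
\label{eq:shift1}\\
\sum_{h\preceq H,\ s(h)=s}\ \prod_{i\geq s+2}\min\{|D_i(h)|,H\}&\lesssim H^{n-s}.
\label{eq:shift2}
\end{align}
\end{lemma}

\begin{proof}
The cone $\{(h,x):\nabla^2F_0(x)h=0\}$ meets the diagonal only at the origin, so
it has dimension at most $n$. Hence the closed cone $V_i=\{h:s(h)\geq i\}$ has
dimension at most $n-i$. In generic linear coordinates $z_1,\dots,z_n$, it meets
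$\{z_{i+1}=\dots=z_n=0\}$ only at the origin. Projecting, we obtain a form
$\Phi_i(z_i,\dots,z_n)$, monic in $z_i$, that vanishes on $V_i$.

For a given $h\notin V_i$, a generic projection separates $h$ from $V_i$. So we can
also arrange that $\Phi_i(h)\neq0$ for all $i>s(h)$. By noetherianity, finitely
many systems $(z,\Phi)$ serve for all $h$. After enlarging $\Sigma$, these systems
are defined over $\oo$, the coordinate changes are invertible over $\oo$, and
$D_i(h)\mid\Phi_i(h)$.

Choose $z_n,z_{n-1},\dots,z_1$ in turn. The condition $d_i\mid\Phi_i(h)$ leaves
$\lesssim1+H/|d_i|$ values of $z_i$, which proves \eqref{eq:shift1}. For
\eqref{eq:shift2}, suppose that $i>s$ and that $z_{i+1},\dots,z_n$ and
$D_{i+1}(h)$ have been chosen. Since $D_{i+1}(h)\mid\Phi_i(h)$, there are
$\lesssim H/\min\{|D_{i+1}(h)|,H\}$ choices for $z_i$. There are then $\lesssim1$
choices for the divisor $D_i(h)$ of $\Phi_i(h)\neq0$. For $i\leq s$, the equation
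$\Phi_i(h)=0$ leaves $O(1)$ choices.
\end{proof}

\subsection{Differencing along multiples}
Let $1\leq H\leq P$ and let $k\preceq P/H$ be a non-zero element of $\oo$. For
$h\preceq H$ put $g_h(x)=(f(x+kh)-f(x))/k$ and
\[
\cS_h(\beta)=P^{-n}\sum_xW\Big(\frac{x+kh}{\ul P}\Big)
\overline W\Big(\frac x{\ul P}\Big)e(\beta g_h(x)).
\]
The polynomial $g_h$ has coefficients in $\oo$ and cubic part $G_h$. If
$\theta\preceq(HP^3)^{-1}$, then $e(\theta g_h(x))$ may be absorbed in the weight.
Fix a set $\mathcal H$ of $\asymp H^n$ vectors $h\preceq H$, and let
\[
\cT_k(\beta)=(\#\mathcal H)^{-2}\sum_{h,h'\in\mathcal H}\cS_{h-h'}(\beta).
\]

\begin{lemma}\label{lem:vdC}
We have $\cT_k\geq0$ and $|S(\alpha)|^2\ll\cT_k(k\alpha)$. If $k$ is prime, then
\[
\sum_{a\bmod k}|S(\alpha+a/k)|^2\ll\cT_k(k\alpha).
\]
\end{lemma}

\begin{proof}
Let $B(x)$ be the mean of $W(y/\ul P)e(\alpha f(y))$ over $y\in x+k\mathcal H$.
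Then $S(\alpha)=P^{-n}\sum B(x)$ and $\cT_k(k\alpha)=P^{-n}\sum|B(x)|^2$, so the
first bound follows from Cauchy's inequality. Since $f(x+kh)\equiv f(x)\bmod k$,
the sum over $a$ equals
\[
|k|\sum_{c\bmod k}\Big|P^{-n}\sum_{f(x)\equiv c\bmod k}B(x)\Big|^2.
\]
For prime $k$ each inner sum has $O(P^n/|k|)$ non-zero terms, and we apply
Cauchy's inequality again.
\end{proof}

\subsection{A bound for all $\alpha$}
The next lemma comes from repeated differencing, as in \cite{BP} and \cite{DW}.

\begin{lemma}\label{lem:weyl}
We have $S(\alpha)\lesssim\hgt(\alpha)^{-n/14}+P^{-n/11}$.
\end{lemma}

\begin{proof}
Put $H=P^{-\ve}\min\{\hgt(\alpha)^{1/7},P^{2/11}\}$, which we may assume is at
least $1$. Let $M=P^2H^3$ and $A=P^\ve H^7$, so that $A^2\leq P^{-9\ve}M$. We
first find $k=k_1k_2$ with
\[
k_1\preceq P/H,\qquad k_2\preceq P/H^2,\qquad\hgt_M(k\alpha)>A.
\]
If $k=1$ fails, take a primitive vector $(q,\ul M(q\alpha-a))$ of height at most
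$A$. Choose a rational prime $\ell\ll\log P$ that is coprime to $|q|$ and lies
below no place of $\Sigma$. When $k$ is a power of $\ell$, the vector
$(q,\ul Mk(q\alpha-a))$ is primitive in $\Lambda_M(k\alpha)$. Take the first $k$
for which its height exceeds $A$. That height is at most $|\ell|A$, so
$\hgt_M(k\alpha)>A$ by Lemma \ref{lem:lattice}(1). By \eqref{eq:compare} we have
$|k/\ell|\leq P^{-6\ve}N/M=P^{2-6\ve}/H^3$, so $k$ factorises as required.

Now difference with shifts $k_1h_1$ and $k_2h_2$. This gives
\[
|S(\alpha)|^2\ll H^{-n}\sum_{h_1\preceq H}|\cS_{h_1}|,\qquad
|\cS_{h_1}|^2\ll H^{-2n}\sum_{h_2\preceq H^2}|\cS_{h_1,h_2}|,
\]
where $\cS_{h_1,h_2}$ is a normalised quadratic sum with Hessian $k\alpha B$, and
$B=\nabla^2G_{h_1}(h_2)$.

Davenport's lemma \cite[Lemma 12.6]{Da} says that, for a real symmetric
$m\times m$ matrix $L$ and $0<z\leq1\leq a$, the number of $y\in\ZZ^m$ with
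$y\ll a$ and $Ly\in\ZZ^m+O(1/a)$ is $O(z^{-m})$ times the number with $y\ll za$
and $Ly\in\ZZ^m+O(z/a)$. Split $x$ into $O(1)$ classes modulo an ideal of the ring
of integers, on which the finite part of the weight is constant, and use a
$\ZZ$-basis of this ideal. Weyl differencing and Davenport's lemma then give
\[
|\cS_{h_1,h_2}|^2\lesssim H^{-4n}\#\{y\preceq H^4:
k\alpha By-w\preceq H^4/P^2\text{ for some }w\in\oo^n\}.
\]
A non-zero entry of $By$ would produce a non-zero vector $\preceq H^7$ in
$\Lambda_M(k\alpha)$. Hence $By=0$, and
$\cS_{h_1,h_2}\lesssim H^{-2\operatorname{rank}B}$.

The cone $\{(h_2,y):By=0\}$ meets the diagonal in dimension $s=s(h_1)$, so it has
dimension at most $n+s$. Thus $B$ has rank $\rho$ for $O(H^{2(\rho+s)})$ vectors
$h_2$, and $\cS_{h_1}\lesssim H^{s-n}$. By \eqref{eq:shift2}, we conclude that
$|S(\alpha)|^2\lesssim H^{-n}$.
\end{proof}

\section{Exponential sums to prime moduli}\label{sec:prime}

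For a polynomial $g$ in $m$ variables, put
$S_q(g,v)=\sum_{x\bmod q}e_q(g(x)+v.x)$. For a form $G$, let $G^*(v)$ be the dual
form. It is an integral polynomial in $v$ and the coefficients of $G$, and for
$v\neq0$ it vanishes exactly when the restriction of $G$ to $v.x=0$ is singular.
When $m=1$ we take $G^*(v)=v$.

\begin{lemma}\label{lem:prime}
Let $g$ have degree $3$ or $4$, with leading form $G$ non-singular modulo $p$. For
$p\nmid b$ and $j\in\{1,2\}$, we have $S_{p^j}(bg,v)\ll|p|^{jm/2}$. Moreover,
\[
\starsum_{b\bmod p}S_p(bg,v)\ll|p|^{(m+1)/2}|(p,G^*(v))|^{1/2}.
\]
\end{lemma}

\begin{proof}
The case $j=1$ is Deligne's bound \cite[Th\'eor\`eme 8.4]{De1}. For $j=2$, the sum
is at most $|p|^m$ times the number of solutions of
$b\nabla g(x)+v\equiv0\bmod p$, and this number is $O(1)$. In the last assertion
we may therefore assume that $p\nmid G^*(v)$. The sum is then
$|p|\sum_{g(x)\equiv0}e_p(v.x)$, and the latter sum is $O(|p|^{(m-1)/2})$. This is
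Katz's theorem \cite[Theorem 4]{Ka} for $m\geq3$, Bombieri's bound for curves
\cite{Bo} for $m=2$, and is trivial for $m=1$.
\end{proof}

As in \cite{HB83}, we need more than the dimension bound for the exceptional $v$.

\begin{lemma}\label{lem:pila}
Let $Z\subsetneq\mathbb A^m_\KK$ be closed, of bounded degree. There are
$O(V^{m-3/2+\ve})$ points $v\in\oo^m$ with $v\preceq V$ that lie on $Z$ but on no
$\KK$-rational affine hyperplane contained in $Z$.
\end{lemma}

\begin{proof}
Components of codimension at least two, and components not defined over $\KK$,
contribute $O(V^{m-2})$. There remain geometrically integral hypersurfaces of
degree $d\geq2$. Following Pila \cite{Pi}, we cut such a hypersurface by
$O(V^{m-2})$ parallel planes. By Bertini's theorem and noetherianity, their
direction can be chosen from a fixed finite set so that the sections are
geometrically integral of degree $d$, apart from those parametrised by a proper
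subvariety of bounded degree. The exceptional planes contribute $O(V^{m-2})$. Each
other section has $O_{d,\ve}(V^{1/d+\ve})$ points, by the Bombieri--Pila bound
over number fields \cite{PS}.
\end{proof}

If $G$ is a non-singular cubic form and $m\geq3$, then $G^*=0$ is geometrically
irreducible and not a hyperplane, by biduality. So Lemma \ref{lem:pila} bounds all
of its points.

We turn to the twisted sums. Let $y\in\oo^n$ and $\lambda=l/k^2$, where
$k,l\in\oo$ are non-zero and $y,k,l\preceq P^{O(1)}$. For $p\nmid kl$ put
\[
T_p(v)=\starsum_{b\neq b'\bmod p}\ \sum_{x\bmod p}
e_p\big(bf(x+y)-b'f(x)+\lambda(\bar b-\bar b')+v.x\big).
\]

\begin{proposition}\label{prop:twisted}
We have $T_p(v)\ll|p|^{(n+3)/2}$. Let $1\leq V\leq P$. For each $v\preceq V$
outside an exceptional set, the stronger bound $T_p(v)\ll|p|^{(n+2)/2}$ holds for
all but $\lesssim1$ primes. The exceptional set has $O(V^{n-1})$ elements, and it
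has $\lesssim V^{n-3/2}$ elements if $G_y$ is non-singular.
\end{proposition}

We use the uniformity theorem of Katz and Laumon \cite{KL}, in the form
\cite[Theorem 2.1]{FK}. Let $\pi:\mathcal Y\to\mathbb A^M_\ZZ$ be an affine
morphism of finite type and let $G$ be a function on $\mathcal Y$. Then
$\mathbb A^M_\ZZ$ has a finite partition into locally closed strata with the
following property. Over any finite field of large characteristic, and for any
non-trivial additive character $\psi$, the sheaves $R^i\pi_!\mathcal L_{\psi(G)}$
are lisse on each stratum, of total rank $O(1)$. The idea of controlling strata by
moments is that of Xu \cite{Xu}; see also \cite{BKW}.

\begin{proof}
We may ignore a fixed finite set of primes. Fix $\gamma=b-b'\neq0$. The
polynomials
\[
\gamma f(x)+b(f(x+y)-f(x))+v.x
\]
all have leading form $\gamma F_0$. By \cite[3.7.3]{De2}, their exponential sums
are, up to sign, the traces of a sheaf that is pure of weight $n$ and lisse on the
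whole affine $b$-line. Its twist by
$\mathcal L_{\psi(\lambda/b-\lambda/(b-\gamma))}$ is totally wild at $b=0$, so has
no $H^2_c$. By \cite[3.3.1]{De2} and the bound for the ranks, the sum over $b$ and
$x$ is $O(|p|^{(n+1)/2})$. This proves the first claim.

We next prove a moment bound. Let $\FF$ be an extension of $\oo/p\oo$ with
$\kappa$ elements, let $\psi$ be $e_p$ composed with the trace, and let $T_\FF$ be
the corresponding sum. We claim that
\begin{equation}\label{eq:moment}
\frac1{\#E(\FF)}\sum_{v\in E(\FF)}|T_\FF(v)|^2\ll\kappa^{n+5/2}
\end{equation}
for $E=\mathbb A^n$, and also for every affine hyperplane $E$ if $G_y$ is
non-singular modulo $p$.

Write $T_\FF(v)=\kappa\sum_x\phi(x)\psi(v.x)$. Weil's bound for Kloosterman sums
gives $|\phi|\leq5$, so the first case follows from Parseval's identity. If $E$ is
given by $u.v=c$, the left side of \eqref{eq:moment} is at most
\[
\kappa^{n+2}\sum_{t\in\FF}|C(t)|,\qquad
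C(t)=\kappa^{-n}\sum_x\phi(x+tu)\overline{\phi(x)}.
\]
It suffices to show that $C(t)\ll\kappa^{-1/2}$ for $t\neq0$. Now $|C(t)|$ is at
most $\kappa^{-2}$ times the sum, over $b_1\neq b_2$ and $b_3\neq b_4$, of the
modulus of the normalised exponential sum of
\[
b_1f(x+tu+y)-b_2f(x+tu)-b_3f(x+y)+b_4f(x).
\]
By Deligne's bound, this sum is $O(\kappa^{-n/2})$ unless $b_4=b_2+b_3-b_1$. In
that case the polynomial is at most cubic, with cubic part $G_w$, where
$w=(b_1-b_2)tu+(b_1-b_3)y$. As $G_y$ is non-singular, Deligne's bound applies for
all but $O(\kappa^2)$ triples $(b_1,b_2,b_3)$. For those triples, Weil's bound
gives $O(\kappa^{-1/2})$ unless the polynomial is constant.

A constant polynomial requires $w=0$, so that $tu=\tau y$ with $\tau\neq0$, and
$b_3=b_1(1+\tau)-b_2\tau$. The quadratic part is then
\[
\tfrac12\tau\big(b_1(\tau+1)-b_2(\tau-1)\big)\,y.\nabla G_y,
\]
which vanishes for only $O(\kappa)$ pairs $(b_1,b_2)$. Hence
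$C(t)\ll\kappa^{-2}(\kappa^{4-n/2}+\kappa^{3/2}+\kappa)$, and \eqref{eq:moment}
follows.

Apply the uniformity theorem with $y,\lambda,v$ and the coefficients of $f$ as
parameters, and specialise everything except $v$. Our vector $v$ lies in a
stratum, defined by equations $A_i(v)=0$ and the non-vanishing of at least one of
some polynomials $B_j(v)$. Say $B_1(v)\neq0$. Call $v$ exceptional unless the $A_i$
vanish identically on a $\KK$-rational affine space $E\ni v$, where
$E=\mathbb A^n$ or, if $G_y$ is non-singular, $E$ may be a hyperplane. The
dimension bound and Lemma \ref{lem:pila} give the stated estimates for the
exceptional set.

Let $v$ be non-exceptional. Discard the $\lesssim1$ primes that divide the
numerator of $B_1(v)$ or, in the hyperplane case, the discriminant of $G_y$. For
any other prime, the reduction $E^\circ$ of $E\cap\{B_1\neq0\}$ contains $v$ and
lies in one stratum. On $E^\circ$, therefore, $T_\FF$ is the trace function of a
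virtual sum $\sum n_i\mathcal F_i$ of distinct irreducible lisse sheaves, with
$n_i\neq0$ and $\sum|n_i|\operatorname{rank}\mathcal F_i\ll1$. Each $\mathcal F_i$
is pure of some integer weight $w_i$, by \cite[3.3.1, 3.4.1]{De2}.

Let $w=\max w_i$. By the trace formula, Deligne's theorem and Schur's lemma, the
mean of $\kappa^{-w}|T_\FF|^2$ over $E^\circ(\FF)$ has Ces\`aro limit
$\sum_{w_i=w}n_i^2\geq1$ as the degree of $\FF$ varies. So \eqref{eq:moment}
forces $w\leq n+2$, as required.
\end{proof}

\section{Evaluation of cubic exponential sums}\label{sec:cubic}

Call a modulus \emph{tame} if its cube-full part has norm at most $P^\ve$. We now
estimate the sums $\cS_h$ of Section \ref{sec:vdC}, using hyperplane sections as
in \cite{BHB} and \cite{MV}.

\begin{proposition}\label{prop:cubic}
Let $1\leq H\leq P^{1/3}$, $H^2\leq R\leq P^2$ and $\theta\preceq(HP^3)^{-1}$. Put
$\omega=\max\{H^{-1},R^{1/2}/P\}$ and $V=R/P$. If $r$ is tame, $|r|\asymp R$ and
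$(b,r)=1$, then
\begin{equation}\label{eq:pointwise}
\sum_{h\preceq H}|\cS_h(b/r+\theta)|\lesssim(H\omega)^n.
\end{equation}
If $R\geq P$, then also
\begin{multline}\label{eq:average}
\sum_{\substack{|r|\asymp R\\r\text{ tame}}}\sum_{h\preceq H}
\Big|\starsum_{b\bmod r}\cS_h(b/r+\theta)\Big|\\
\lesssim R^2\Big(1+\frac{(H\omega)^2}V+(H\omega)^n(R^{-1/2}+V^{-3/2})\Big).
\end{multline}
\end{proposition}

\begin{proof}
Let $B=C\log P/\log\log P$, with $C$ large. Write $r=r_0r_1c^2$ with coprime
factors and $r_1c$ square-free, where $r_0$ collects the cube-full part and the
primes of residue characteristic at most $B$. Then $|r_0|\lesssim1$, and we bound
sums modulo $r_0$ trivially.

Given $h$ and $r$, we change variables so that the restriction of $G_h$ to the
first $m$ coordinates is non-singular over $\KK$ for all $m\leq n-s(h)$, and
non-singular modulo $p$ for all $p\mid r_1c$ and $m\leq n-s_p(h)$. This can be done
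with a lower unitriangular integer matrix $A$ with entries in $[0,B]$. Indeed, by
Bertini's theorem each condition is the non-vanishing of a non-zero polynomial of
bounded degree in the entries. So it fails for a proportion $O(1/B)$ of the
matrices, and there are $O(B/C)$ conditions. There are $\lesssim1$ matrices in
all, and they distort the weight only by powers of $\log P$.

Put
\[
\rho_i=\prod_{p^j\|r_1c^2,\ s_p(h)\geq i}|p|^{j/2}.
\]
Let $t$ be the largest index $i\leq n$ with $\rho_i\geq H$, or $0$ if there is
none, and put $m=n-t$. Fix the last $t$ variables, which turns $g_h$ into a
polynomial $g$ with cubic part $G$, and apply \eqref{eq:poisson} in the other $m$.
For a prime with $s_p(h)>t$, we fix $s_p(h)-t$ further variables in the complete
sum before using Lemma \ref{lem:prime}. Thus
$S_r(bg,v)\lesssim R^{m/2}\prod_{i>t}\rho_i$, and
\begin{equation}\label{eq:slice}
\cS_h(b/r+\theta)\lesssim\omega^m\prod_{i>t}\rho_i
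=(H\omega)^mH^{-n}\prod_{i=1}^n\min\{\rho_i,H\}.
\end{equation}
We have $\rho_i\leq|d_i|$, where $d_i=(r_1c,D_i(h))$, and there are $\lesssim1$
possible tuples $(d_i)$. So \eqref{eq:pointwise} follows from \eqref{eq:shift1}.

Now let $R\geq P$ and put $s=s(h)$. Then $t\geq s$, since $|r_1c^2|^{1/2}\geq H$.
With $G^*=0$ when $m=0$, and $\Delta=D_{s+1}(h)G^*(v)$, Lemma \ref{lem:prime}
gives
\[
\starsum_bS_r(bg,v)\lesssim R^{(m+1)/2}|c|\,|(r_1,\Delta)|^{1/2}\prod_{i>t}\rho_i.
\]
The right side of \eqref{eq:slice} is at most
\[
(H\omega)^mH^{s-n}\rho_{s+1}\prod_{i\geq s+2}\min\{|D_i(h)|,H\}.
\]
We fix $h,A,t,v$, which determine $\Delta$, and sum over $r$. The factor depending
on $r$ is $\rho_{s+1}|c||(r_1,\Delta)|^{1/2}$. If $G^*(v)\neq0$, it is at most
$|c||(r_1c,\Delta)|$, and its sum is $\lesssim R$. In every case it is
$O(R^{1/2}|(r_1c,D_{s+1}(h))|)$, and its sum is $\lesssim R^{3/2}$.

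The proportion of $v\preceq P^\ve V$ with $G^*(v)=0$ is $\lesssim\delta_m$, where
$\delta_0=1$, $\delta_1=\delta_2=V^{-1}$, and $\delta_m=V^{-3/2}$ for $m\geq3$.
Summing over $h$ by \eqref{eq:shift2}, we obtain the bound
$R^2\sum_m(H\omega)^m(R^{-1/2}+\delta_m)$. This gives \eqref{eq:average}.
\end{proof}

\section{A large sieve on the projective line}\label{sec:sieve}

Let $\Lambda$ be a lattice. For primitive vectors $x,x'$, let
$\Delta=\Delta(x,x')\in\oo$ be their determinant in a basis of $\Lambda$. The
projective line $\PP_d=\PP(\Lambda/d\Lambda)$ has
$\varrho(d)=|d|\prod_{p\mid d}(1+1/|p|)$ points, and we give it the uniform
probability measure. A function on $\PP_d$ is \emph{new} if it is orthogonal to all
functions coming from proper divisors of $d$. Let $\Pi_d(x,x')$ be the kernel of
the projection onto the new functions. It is positive semi-definite,
multiplicative in $d$, and satisfies
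\begin{equation}\label{eq:Pi}
\sum_{c\mid d}\Pi_c(x,x')=\varrho(d)1_{d\mid\Delta}.
\end{equation}

Let $\cN(A,D)$ be the supremum of the operator norm of $\sum_{|d|\leq D}\Pi_d$,
over all lattices of covolume at least $1/A$ and all sets of pairwise
non-proportional primitive vectors with $\|x\|_v\leq1$ for every $v$. If $A<1$ such
a set has at most one element, and $\cN(A,D)\ll D^2$. In this section only,
$\lesssim$ allows a factor $((2+A)D)^\ve$, for every $\ve>0$.

\begin{proposition}\label{prop:sieve}
We have $\cN(A,D)\lesssim A+D^2$.
\end{proposition}

For $\KK=\QQ$ this is a form of Young's theorem \cite{Yo}. We follow his
divisor-switching recursion, and use reciprocity where he uses the functional
equation. The final iteration goes back to Heath-Brown \cite{HB95}.

\begin{lemma}\label{lem:switch}
We have $\cN(A,D)\lesssim D^2+A^2$. If $\theta\geq1$ and
$\cN(A,D)\lesssim A+D^{2\theta}$ for all $A$ and $D$, then
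$\cN(A,D)\lesssim D^2+A^{2-1/\theta}$ for all $A$ and $D$.
\end{lemma}

\begin{proof}
Suppose that $D^2\geq A\geq1$. Fix a prime $p_0$ and a smooth function $w\geq0$,
compactly supported in $(1/2,\infty)$, with $w\geq1$ on $[1,|p_0|]$. Put
$a_c=\sum_{c\mid d}w(|d|/D)/\varrho(d)$. Then $a_c\geq0$, and $1\lesssim Da_c$ for
$|c|\leq D$.

If $x\neq x'$ then $1\leq|\Delta|\leq A$. Put $B=2A/D$. By \eqref{eq:Pi} and the
substitution $d\mapsto\Delta/d$,
\[
\sum_ca_c\Pi_c=\sum_{d\mid\Delta}w\Big(\frac{|d|}D\Big)
=\sum_{|c|\leq B}\Pi_c\sum_{c\mid d}\frac1{\varrho(d)}
w\Big(\frac{|\Delta|}{|d|D}\Big).
\]
On the diagonal the left side is $O(D)$. When $D>2A$ the right side is empty,
which gives the first claim by monotonicity in $D$.

Let $\zeta_\oo$ be the zeta function of $\oo$. Comparing Euler factors shows that
\[
Z_c(s)=\sum_{c\mid d}\frac1{\varrho(d)|d|^s}
=\frac{\zeta_\oo(1+s)}{\varrho(c)|c|^s}
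\prod_{p\nmid c}\Big(1-\frac{|p|^{-1-s}}{|p|+1}\Big).
\]
Write $a_c$ and the last inner sum as Mellin integrals, and move both to
$\Re s=-\tau$, where $0<\tau<1$. The residues at $s=0$ agree. Hence, off the
diagonal,
\begin{equation}\label{eq:mellin}
\sum_{|c|>B}a_c\Pi_c=\sum_{|c|\leq B}\frac{\Pi_c}{2\pi i}\int_{(-\tau)}
\Big(\tilde w(-s)\Big(\frac{|\Delta|}D\Big)^s-\tilde w(s)D^s\Big)Z_c(s)\,ds.
\end{equation}
Here $Z_c(s)\lesssim|c|^{\tau-1}(1+|s|)^{O(1)}$. With $\tau=1-\ve$, the term
involving $D^s$ has operator norm $\lesssim(A+B^{2\theta})/D\ll D+B^{2\theta-1}$.

For the other term, we may first split the vectors into $\lesssim1$ classes. We
can then assume that their heights are comparable and that, after interchanging
the coordinates at some places, $x=b(1,\xi)$ with $\xi\preceq1$. After rescaling
the lattice and multiplying by units, we have $b\approx1$ and
$|\Delta|=A'|b||b'||\xi-\xi'|$, where $1/A'$ is the new covolume and $A'\ll A$.

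Restrict to $|c|\asymp C$. Use a smooth partition of unity to restrict to
$(\xi-\xi')/t\approx1$, for one of $\lesssim1$ elements $t\in\VV^\times$. Divide the
$\xi$ into cells on which $(\xi-\xi_0)/t\preceq1$. Each cell interacts with $O(1)$
others, and we separate $\xi$ from $\xi'$ by Fourier inversion. The vectors in one
cell lie in the image of the unit ball under a matrix whose determinant has norm
$O(|t|)$. Choosing $\tau=\ve$ or $\tau=1-\ve$, we see that this piece has norm
\[
\lesssim\frac1C\min\Big\{1,\frac{CD}{A'|t|}\Big\}(A'|t|+C^{2\theta})
\ll D+B^{2\theta-1}.
\]

By positivity, \eqref{eq:mellin} now bounds the contribution of $B<|c|\leq D$, and
the hypothesis bounds that of $|c|\leq B$. We get
$\cN(A,D)\lesssim D^2+D(A/D)^{2\theta-1}$ whenever $D^2\geq A$. For general $D$,
apply this with $D$ increased to $\max\{D,A^{1-1/(2\theta)}\}$.
\end{proof}

\begin{lemma}\label{lem:dual}
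If $\theta\geq1$ and $\cN(A,D)\lesssim D^2+A^\theta$ for all $A$ and $D$, then
$\cN(A,D)\lesssim A+D^{2\theta}$ for all $A$ and $D$.
\end{lemma}

\begin{proof}
In the basis of Lemma \ref{lem:lattice}, the vectors become coprime pairs $(a,b)$
with $a\preceq A_1$ and $b\preceq A_2$, where $A_1A_2\ll A$ and $A_2\ll A_1$. The
pair with $b=0$ contributes $O(D^2)$, and we discard it.

For each $d$, split the pairs according to $g=(b,d)$, and write $b=gc$. We compute
the local factor of $\Pi_d$ on one block from \eqref{eq:Pi}. At $p^j\,\|\,d$, with
$p^i\,\|\,g$, it is at most $(1+1/|p|)|p|^i$ times the Ramanujan sum of
$a\bar c-a'\bar c'$ modulo $p^{j-i}$, as a quadratic form. The one exception is
$(i,j)=(0,1)$, where the constant $1/|p|$ must be added. These constants cost a
logarithm in total, and each $b$ has $\lesssim1$ divisors. So
\[
\cN(A,D)\lesssim D^2+\max_{|g|\leq D}|g|\mathcal M_g,
\]
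where $\mathcal M_g$ is the squared norm of the matrix $e_d(ta\bar c)1_{(c,d)=1}$.
Its rows are the reduced fractions $\gamma=t/d\preceq1$, distinct modulo $\oo$,
with $|d|\leq D'=D/|g|$. Its columns are the coprime pairs $(a,c)$ with
$a\preceq A_1$ and $0\neq c\preceq A_2/|g|$.

By reciprocity, $e_d(ta\bar c)=e_c(-at\bar d)e(\gamma a/c)$. Split the columns into
$\lesssim1$ classes with $c/c_0\approx1$, and put $z=\ul{A_1}/c_0$, so that
$1/z\preceq1$. For fixed $c$ and $a\bmod c$, the quotient $u=a/c$ runs over the
elements of a coset of $\oo$ with $u/z\preceq1$. Choose a weight $\varphi$ whose
Fourier transform has modulus at least $1$ at all these $u/z$. For any
coefficients $\beta'_\gamma$, Bessel's inequality gives
\[
\sum_u\Big|\sum_\gamma\beta'_\gamma e(u\gamma)\Big|^2
\ll|z|^2\int_\VV\Big|\sum_\gamma\beta'_\gamma\varphi(z(y-\gamma))\Big|^2dy.
\]
Take $\beta'_\gamma=\beta_\gamma e_c(-at\bar d)1_{(c,d)=1}$, and sum over $c$ and
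$a\bmod c$. As functions of $(t:d)\in\PP_c$, the $e_c(-at\bar d)1_{(c,d)=1}$ are
new, mutually orthogonal and of norm at most $1$. So their sum is dominated by
$\Pi_c$. For fixed $y$, the pairs $(t,d)$ lie in the image of the unit ball under
a matrix whose determinant has norm $O(D'^2/|z|)$. The hypothesis therefore gives
\[
\mathcal M_g\lesssim\max_{c_0}|z|\big(|c_0|^2+(D'^2/|z|)^\theta\big)
\ll A/|g|+(D/|g|)^{2\theta},
\]
which suffices.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sieve}]
The two lemmas give $\cN(A,D)\lesssim A+D^{2\theta}$ for $\theta=2$, and allow us
to replace $\theta$ by $2-1/\theta$. So the bound holds with $\theta=1+1/j$ for
every $j\geq1$.
\end{proof}

\section{Approximations with factorable denominators}\label{sec:approx}

Let $j\in\{2,3\}$, and suppose that
\[
P^{1/2}\leq K,\qquad K^{2j}\ll M\leq N,\qquad1\leq U^2\ll K.
\]
Put $Q=UM^{1/2}$ and $R=Q/K$. We consider approximations
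\begin{equation}\label{eq:approx}
\alpha-\frac b{kr}\preceq\frac1M,\qquad(b,kr)=1,
\end{equation}
in which $k$ is prime with $K<|k|\leq2K$, and $r$ is tame with $|r|\asymp R$. Call
$\alpha$ \emph{good} if it has $\gg U^2/\log P$ of them.

\begin{lemma}\label{lem:good}
With suitable implied constants in these definitions, the set of $\alpha$ that are
not good and satisfy $M^{1/2}/U\leq\hgt_M(\alpha)\leq Y$ has measure
\[
\lesssim\min\{1,Y^2/M\}U^{-2j}+U^{-6}.
\]
\end{lemma}

\begin{proof}
We may assume that $U\geq P^\ve$ and $\hgt_M(\alpha)\asymp Y$. By Lemma
\ref{lem:lattice}, and adding multiples of $\e_1$ to $\e_2$, the lattice
$\Lambda_M(\alpha)$ has $\gg M/Y^2$ bases of determinant $\ul M$ with
$\e_1\preceq Y$ and $\e_2\preceq M/Y$. Their first coordinates form coprime pairs
$x=(x_1,x_2)$. The rescaled pair $(x_1/\ul Y,x_2\ul Y/\ul M)$ has norm $\asymp1$ at
every place, being a row of a bounded matrix of determinant $1$.

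The determinant condition fixes the numerators $(a_1,a_2)$ modulo $\oo x$. So each
pair $x$ arises from a set of $\alpha$ of measure $O(1/M)$. It follows that the
$\alpha$ all of whose pairs lie in a given set $\mathcal E$ have measure
\begin{equation}\label{eq:transfer}
\ll Y^2M^{-2}\#\mathcal E.
\end{equation}

Split the rescaled pairs into $O(1)$ small sets. For each we can choose a set
$\mathcal W$ of $\asymp U^2$ coprime pairs $(u_1,u_2)$, with $u_1\approx Q/Y$ and
$u_2\approx QY/M$, such that $m=u_1x_1+u_2x_2\approx Q$ throughout. Here we use
that $Q/Y\gg1$ and $QY/M\gg1$. The primitive vector $u_1\e_1+u_2\e_2\preceq Q$
gives a reduced fraction with $\alpha-b/m\preceq1/M$.

For each prime $k$, let $z_k(x)$ count the elements of $\mathcal W$ with $k\mid m$.
This is a function on $\PP_k$ with mean $\bar z_k=\#\mathcal W/(|k|+1)$. It is
$O(1+U^2/K)=O(1)$ by Lemma \ref{lem:lattice}(3), so its variance is $O(U^2/K)$.
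Split the primes into sets $\cK_1,\dots,\cK_j$ of comparable size, and put
\[
Z(x)=\prod_{i=1}^j\sum_{k\in\cK_i}(z_k(x)-\bar z_k).
\]
This is a sum of new functions to the distinct moduli $k_1\cdots k_j$, and their
squared norms add up to $O(U^{2j})$. The dual form of Proposition
\ref{prop:sieve} gives $\sum_x|Z(x)|^2\lesssim MU^{2j}$.

If $\sum_kz_k(x)<cU^2/\log P$ with $c$ small, then $|Z(x)|\gg(U^2/\log P)^j$. This
happens for $\lesssim MU^{-2j}$ pairs. By \eqref{eq:transfer}, outside a set of
measure $\lesssim Y^2M^{-1}U^{-2j}$ there are enough approximations, if we ignore
tameness.

Each $m$ has $O(1)$ prime factors $k$, so it remains to bound the number of
fractions $b/m$ for which $m$ has a cube-full divisor $t$ with $|t|>P^\ve$. Put
$T=U^6P^{-\ve}$. By Lemma \ref{lem:lattice}(3), those with $|t|\leq T$ number
\[
\ll\sum_t(1+U^2/|t|)\ll T^{1/3}+U^2P^{-2\ve/3}\ll U^2P^{-\ve/3}.
\]

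Let $\mu(\alpha)$ count those with $|t|>T$. They involve $O(QT^{-2/3})$ moduli $m$,
so $\int\mu\ll U^2T^{-2/3}\lesssim U^{-2}$. For given $m$ and $m'$, there are
$O(U^2)$ pairs of fractions modulo $\oo$ with $0\neq b/m-b'/m'\preceq1/M$. Indeed,
$bm'-b'm\preceq U^2$ is a non-zero multiple of $(m,m')$, and each value occurs
$|(m,m')|$ times. Hence
\[
\int\mu^2\ll\int\mu+(U^2T^{-2/3})^2\lesssim U^{-2}.
\]
So $\mu\leq U^2P^{-\ve/3}$ outside a set of measure $\lesssim U^{-6}$.
\end{proof}

\subsection{Sets of small measure}

\begin{proposition}\label{prop:sparse}
Let $P^{8/5}\leq Y\leq P^{1.81}$, and suppose that $\hgt(\alpha)\geq Y$ on a
measurable set $\cB$. Then
\[
\int_\cB|S|\lesssim\meas(\cB)(P/Y)^{23/6}+P^{-4.01}.
\]
\end{proposition}

\begin{proof}
Let $P^{1/5}\leq H\leq P^{1/3}$ and put $\eta=H^3/P$. We claim that
\begin{equation}\label{eq:large}
\hgt(\alpha)\geq PH^3\quad\Longrightarrow\quad S(\alpha)\lesssim H^{-23/2}
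\end{equation}
outside a set of measure $\lesssim\eta^{24/5}$.

For $K\leq P/H$, take $M=KHP^3$ and $R=P^2/H^2$. Then $U^2=KP/H^5\leq K$ and
$M^{1/2}/U=PH^3$. One approximation \eqref{eq:approx} gives
$k\alpha-b/r\preceq(HP^3)^{-1}$, and hence $S(\alpha)\lesssim H^{-23/2}$, by Lemma
\ref{lem:vdC} and \eqref{eq:pointwise}. We use Lemma \ref{lem:good} twice.

First take $j=3$ and $K=(HP^3)^{1/5}$, so that $M=K^6$ and $U^{-6}=\eta^{24/5}$.
By \eqref{eq:compare}, this deals with all $\alpha$ of height at least
$PH^3N/M=P^2\eta^{3/5}$. For the others take $j=2$ and $K=P/H$, so that $M=N$ and
$U=1/\eta$. The exceptional measure is then $\lesssim\eta^{6/5+4}+\eta^6$. This
proves the claim.

Apply \eqref{eq:large} as $H$ decreases dyadically from
$(Y/P)^{1/3}\leq P^{0.27}$ to $P^{1/5}$. The first value gives the first term of
the proposition. Each later value contributes
\[
\lesssim H^{-23/2}\eta^{24/5}=H^{2.9}P^{-4.8}\leq P^{-4.017}.
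\]
What remains has measure $\lesssim P^{-1.92}$. On it $S\lesssim P^{-23/11}$, by
Lemma \ref{lem:weyl}, and $1.92+23/11>4.01$.
\end{proof}

\subsection{Functions of small mean square}

\begin{proposition}\label{prop:L2}
Let $1\leq U_0\ll P^{0.242}$. Suppose that $\Theta$ is supported where
$\hgt(\alpha)\geq P^2/U_0$, and that $\|\Theta\|_\infty\lesssim1$ and
$\|\Theta\|_2\lesssim U_0^{-2}$. Then $\int|\Theta S|\lesssim P^{-4.005}$.
\end{proposition}

\begin{proof}
For $U_0\leq U\ll P^{0.242}$, define $H$ by $H^{22}=P^{7.01}U^{-4}$. Take $j=2$,
$M=N$ and $K=P/H$, so that $R=UPH$. Let $\cG_U$ be the set of good $\alpha$. We
count each of its points with the multiplicity of its approximations, and group
the numerators $b$ by their classes modulo $r$. The second part of Lemma
\ref{lem:vdC} gives
\[
\int_{\cG_U}|S|^2\lesssim U^{-2}\sum_k\int_{z\preceq1/N}
\sum_r\starsum_{b\bmod r}\cT_k(b/r+kz)\,dz.
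\]
We have $U^2=K^2R^2/N$ and $(H\omega)^2\leq V$. So \eqref{eq:average} yields
\begin{align*}
\int_{\cG_U}|S|^2
&\lesssim K^{-1}\Big(H^{-23}+(R^{1/2}/P)^{23}(R^{-1/2}+V^{-3/2})\Big)\\
&=P^{-1}H^{-22}+U^{11}H^{12}P^{-13}+U^{10}H^{11}P^{-25/2}\\
&\leq U^4\big(P^{-8.01}+U^{53/11}P^{-9.176}+U^4P^{-8.995}\big)\ll U^4P^{-8.01}.
\end{align*}

Let $U$ double from $U_0$ to some $U_1\asymp P^{0.242}$. By Lemma \ref{lem:good},
the part of the support of $\Theta$ outside $\cG_U$ has measure $\lesssim U^{-4}$.
By Cauchy's inequality, each of the sets $\cG_{U_0}$ and $\cG_{2U}\setminus\cG_U$
therefore contributes $\lesssim P^{-4.005}$.

There remains the part of the support outside $\cG_{U_1}$. Where
$\hgt(\alpha)>P^{1.9}$, it has measure $\lesssim P^{-0.968}$, and we apply
Proposition \ref{prop:sparse} with $Y=P^{1.81}$. Elsewhere it has measure
$\lesssim P^{-1.168}$, by Lemma \ref{lem:good}, and we take $Y\asymp P^{1.758}$.
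Both contributions are acceptable, since
\[
0.968+\tfrac{23}6\cdot0.81>4.07,\qquad1.168+\tfrac{23}6\cdot0.758>4.07.\qedhere
\]
\end{proof}

\section{Bounds for the minor arcs contribution, small height}\label{sec:small}

Put
\[
\chi_Y(\alpha)=\chi(\hgt(\alpha)/Y)-\chi(2\hgt(\alpha)/Y).
\]
The cut-off in Proposition \ref{prop:minor} is the sum of the $\chi_Y$ over
$Y=2^iP^{1/10}\leq P^2/4$ with $i\geq1$, and of a bounded function supported where
$\hgt(\alpha)\gg P^2$. Proposition \ref{prop:L2} with $U_0\asymp1$ deals with the
last function. It therefore suffices to show that
\begin{equation}\label{eq:goal}
\int\chi_YS\ll P^{-4-\delta}\qquad(P^{1/10}\leq Y\leq P^2/4).
\end{equation}
By Lemma \ref{lem:lattice}(1), the lattice $\Lambda_N(\alpha)$ has at most one
primitive vector of height at most $2Y$, up to units. For a given $q$, the $z$ with
$|q|\,\|(1,\ul Nz)\|\leq2Y$ have measure $\lesssim Y/(N|q|)$.

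In this section we prove \eqref{eq:goal} for $Y\leq P^{1.758}$.

\begin{lemma}\label{lem:direct}
If $|q|\,\|(1,\ul Nz)\|\leq2Y$, then
\[
\starsum_{a\bmod q}S(a/q+z)\lesssim
|q||q_1|^{-1/2}\big(|q_1q_2|^{-1/2}+Y^{1/2}/P\big)^{22}.
\]
\end{lemma}

\begin{proof}
Choose $t\in\VV^\times$ with $|t|_v\asymp|\ul P|_v\|(1,\ul Nz)\|_v^{-1/2}$ for all
$v$. Split $W(x/\ul P)$ smoothly into $O((P/|t|)^n)$ pieces with
$(x-x_0)/t\preceq1$. On each piece, the non-linear part of $zf(x)$ is absorbed in
the weight. By \eqref{eq:poisson}, the sum is
\[
\ll|q|^{-n}\max_{v_0}\sum_{t(v-v_0)/q\preceq P^\ve}\Big|\starsum_aS_q(af,v)\Big|.
\]
Put $V=|q|/|t|\ll(|q|Y)^{1/2}/P$.

For $q_1$ and $q_2$ we use Lemma \ref{lem:prime}. Write $q_3=c^2d$ with $d$
square-free, so that $d\mid c$. Substitute $x=s+cu+cdw$, with $s,w$ modulo $c$ and
$u$ modulo $d$. The sum over $w$ is linear and that over $u$ is a Gauss sum, so
\[
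|S_{q_3}(af,v)|\leq|q_3|^{n/2}
\sum_{\substack{s\bmod c\\c\mid a\nabla f(s)+v}}M_d(s)^{1/2},
\]
where $M_d(s)$ is the size of the kernel of $\nabla^2f(s)$ modulo $d$. The variety
$\nabla^2f(s)u=0$ has dimension at most $n$ modulo each prime, since its leading
forms define a cone meeting the diagonal only at the origin. Hence
$\sum_sM_d(s)\lesssim|c|^n$.

For fixed $s$ and $a\bmod q_3$, the vector $v$ lies in one class modulo $c$. By our
choice of coordinates, the pure power of $v_1$ in $F_0^*$ has a unit coefficient.
Summing over $v_1$ first, we find that
\[
\sum_v|(q_1,F_0^*(v))|^{1/2}\lesssim(1+V/|c|)^{n-1}(|q_1|^{1/2}+V/|c|).
\]
The total is therefore
\[
\lesssim|q|^{1-n/2}|q_1|^{-1/2}(|c|+V)^{n-1}(|c||q_1|^{1/2}+V).
\]
The last factor is $O(|q|^{1/2})$, and $|c|^2\leq|q_3|$. The lemma follows.
\end{proof}

Restrict to moduli with $|q_1q_2|\asymp B$ and $|\rad q_3|\asymp C$, so that
$BC^3\ll Y$. There are $\lesssim C$ possibilities for $q_3$. By Lemma
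\ref{lem:direct}, these moduli contribute
\[
\lesssim YB^{1/2}C(B^{-11}+Y^{11}P^{-22})\ll YCB^{-21/2}+Y^{25/2}P^{-22}
\]
to $N\int\chi_YS$. The last term is at most $P^{-0.025}$. The term before it is at
most $Y^{-1/20}$ if $B^{10}\geq YC$.

Suppose then that $B^{10}<YC$. The corresponding arcs form a set $\cB$ of measure
$\lesssim T/N$, where $T=YBC$. Our two inequalities for $B$ and $C$ imply that
\[
T\leq(YC)^{11/10},\qquad T\ll Y^{44/31},\qquad BC^2\ll Y^{22/31}.
\]
We bound $J=N\int_\cB|S|$ in three cases.

If $T\leq P^{2.09}$, then Lemma \ref{lem:weyl} gives
$J\lesssim T(Y^{-23/14}+P^{-23/11})\ll P^{-0.0009}$.

If $Y\geq2P^{8/5}$, then Proposition \ref{prop:sparse} gives
$J\lesssim Y^{44/31}(P/Y)^{23/6}+P^{-0.01}\ll P^{-0.01}$.

Finally, let $T>P^{2.09}$ and $Y<2P^{8/5}$. Take $H=T^{1/11}\ll P^{0.21}$ and the
cube-free modulus $r=q_1q_2(\rad q_3)^2$. Its norm $R$ satisfies
\[
P^{0.79}\ll T^{21/11}Y^{-2}\ll BC^2\asymp R\ll P^{1.14}.
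\]
In particular $H^2\leq R\leq P^2/H^2$, and $Y/R\ll Y^3T^{-21/11}\ll P/H$. For
$\alpha=a/q+z\in\cB$ we have $|q/r|\,\|(1,\ul Nz)\|\ll Y/R$. So some associate $k$
of $q/r$ satisfies $k(1,\ul Nz)\preceq P/H$. Then $k\alpha=b/r+\theta$ with
$(b,r)=1$ and $\theta\preceq(HP^3)^{-1}$. Lemma \ref{lem:vdC} and
\eqref{eq:pointwise} give $J\lesssim TH^{-23/2}=T^{-1/22}$.

This proves \eqref{eq:goal} for $Y\leq P^{1.758}$.

\section{Bounds for the minor arcs contribution, large height}\label{sec:large}

Let $P^{1.758}<Y\leq P^2/4$, and put
\[
L=N/Y^2,\quad Q=N/Y,\quad K=Q^{1/3},\quad R=Q^{2/3},\quad H=P/K.
\]
Then $L\leq P^{0.484}$, $Q\leq P^{2.242}$ and $P^{4/3}\leq R=P^2/H^2\leq P^{3/2}$.

\subsection{Covering the arcs}
Using a smooth partition of unity for the action of $\oo^\times$, write
\[
\chi_Y(\alpha)=\sum_{\e\in\Lambda_N(\alpha)\text{ primitive}}\varphi_0(\e/\ul Y).
\]
Here $\varphi_0\geq0$ is a weight on $\VV^2$, supported where $\|\cdot\|_v\asymp1$
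for all $v$, and the sum has $O(1)$ non-zero terms.

For $\e$ in the support of $\varphi_0$, choose $\e'$ with $\det(\e,\e')=1$. We can
fix a weight $w\geq0$, compactly supported in $\VV^\times\times\VV$, such that
$J(\e)=\int_\VV w(\e'+t\e)\,dt\geq1$ for all these $\e$. Put
$\varphi=\varphi_0/J$. For a function $\nu$ on $\oo$, define
\[
\Psi_\nu(\alpha)=\frac1L
\sum_{\substack{\e,\e'\in\Lambda_N(\alpha)\\\det(\e,\e')=\ul N}}
\varphi(\e/\ul Y)w(\e'/\ul Q)\nu(m),
\]
where $m\approx Q$ is the first coordinate of $\e'$. For fixed $\e$, the vector
$\e'$ runs over a coset of $\oo\e$. So Poisson summation shows that
\begin{equation}\label{eq:Psi1}
\Psi_1=\chi_Y+O(1/L).
\end{equation}

From now on $r$ runs over the primes with $R<|r|\leq2R$, and
\[
\nu(m)=\Big(\sum_r\frac1{|r|}\Big)^{-1}\#\{r:r\mid m\}.
\]
Thus $\nu\lesssim1$ and $\Psi_\nu\lesssim1$.

Write $\e'=(m,m\zeta)$, so that $\alpha=b/m+\zeta/\ul N$ with $(b,m)=1$. Then
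$\e=(q,q\zeta-\ul N/m)$, where $q$ runs over the class $-\bar b$ modulo $m$. The
product
\[
\Omega(m,q,\zeta)=\varphi(\e/\ul Y)w(\e'/\ul Q)
\]
is a weight in the variables $(m/\ul Q,q/\ul Y,\zeta)$. In what follows, $m$ and
$q$ run over elements of $\oo$, rather than ideals.

\begin{lemma}\label{lem:variance}
We have $\|\Psi_{\nu-1}\|_2\lesssim1/L$.
\end{lemma}

\begin{proof}
Put $\nu_0=\nu-1$. Apply Cauchy's inequality to the $O(1)$ vectors $\e$, and expand
the square. This gives
\[
\|\Psi_{\nu_0}\|_2^2\ll\frac1{L^2N}\sum_{(m,q)=1}\sum_{j\preceq L}
\nu_0(m)\nu_0(m+jq)\Omega_j(m,q),
\]
where
\[
\Omega_j(m,q)=\int\varphi(\e/\ul Y)^2w(\e'/\ul Q)w((\e'+j\e)/\ul Q)\,d\zeta
\]
is a weight in $(m/\ul Q,q/\ul Y)$.

We may drop the condition $(m,q)=1$, because every class of $m$ modulo $q$
contributes a non-negative amount. For $q=0$ this is clear. For $q\neq0$, take the
second coordinate of $\e$ as the variable of integration; the sum over $j$ and over
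$m$ in the class then becomes a square.

The terms with $j=0$ contribute $\lesssim QY/(L^2N)=L^{-2}$. If $j\neq0$, then
$r\nmid j$ for every $r$. The function $q\mapsto1_{r\mid m+jq}-1/|r|$ therefore has
mean zero modulo $r$. Since $R\leq Y^{0.9}$, the sum over $q$ is negligible by
\eqref{eq:poisson}.
\end{proof}

Poisson summation in $q$ also gives
\[
\sum_{q\equiv-\bar b\bmod m}\Omega(m,q,\zeta)
=\sum_{l\in\oo}c_l(m,\zeta)e_m(l\bar b),
\]
where $c_l\ll1/L$, and only the terms with $l\preceq P^\ve L$ matter. Write
$\Psi_\nu=\Psi^0+\Psi^*$, where $\Psi^0$ comes from $l=0$.

By Lemma \ref{lem:lattice}(3), each $\alpha$ has $O(L)$ relevant vectors $\e'$, so
$\Psi^0\lesssim1/L$. These vectors are primitive and of height $\asymp Q$, so
$\hgt(\alpha)\gg Y$ on the support of $\Psi^0$, by Lemma \ref{lem:lattice}(1). In
view of \eqref{eq:Psi1} and Lemma \ref{lem:variance}, the function
\[
\Theta=\chi_Y-\Psi^*=(\chi_Y-\Psi_1)-\Psi_{\nu-1}+\Psi^0
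\]
satisfies the hypotheses of Proposition \ref{prop:L2} with $U_0\asymp L^{1/2}$.
Hence
\begin{equation}\label{eq:reduce}
\int(\chi_Y-\Psi^*)S\lesssim P^{-4.005}.
\end{equation}

\subsection{The Kloosterman refinement}
Let $\Kl(a,l;m)=\sum_b^*e_m(ab+l\bar b)$. We write $m=kr$, where $k\approx K$, and
absorb $e(\zeta f(x)/\ul N)$ in the weight $W$. Since $LN=Q^2$, we obtain
\begin{equation}\label{eq:unfold}
\int\Psi^*S\lesssim Q^{-2}\sup_{\zeta\preceq1}\ \max_{0\neq l\preceq P^\ve L}\
\sum_{k\approx K}\sum_r|\cK(k,r)|,
\end{equation}
where
\[
\cK(k,r)=P^{-n}\sum_xW(x/\ul P)\Kl(f(x),l\bar r^2;k)\Kl(f(x),l\bar k^2;r).
\]
Here $r\nmid kl$, by comparison of norms.

The first Kloosterman sum depends only on $x\bmod k$. By Weil's bound it is
$\lesssim K^{1/2}|(k,l)|^{1/2}$. Cauchy's inequality over the classes modulo $k$
therefore gives
\[
|\cK(k,r)|^2\lesssim K|(k,l)|H^{-n}\sum_{h\preceq H}|C_h(r)|,
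\]
where
\[
C_h(r)=P^{-n}\sum_xW_h(x/\ul P)\starsum_{b,b'\bmod r}
e_r\big(bf(x+kh)-b'f(x)+l\bar k^2(\bar b-\bar b')\big)
\]
and $W_h$ is the weight occurring in $\cS_h$.

The terms with $b=b'$ add up to $\sum_b^*\cS_h(bk/r)$. By \eqref{eq:pointwise},
they contribute $\lesssim R^2$ to $\sum_r\sum_h|C_h(r)|$.

Put $V=R/P$. By \eqref{eq:poisson}, the remaining part of $C_h(r)$ is
\[
\ll R^{-n}\sum_{v\preceq P^\ve V}|T_r(v)|,
\]
where $T_r$ is formed with $y=kh$ and $\lambda=l/k^2$. Note that
$R^{-n}V^nR^{(n+2)/2}=RH^{-n}$, and that $G_h$ is singular for $O(H^{n-1})$ of the
vectors $h$. We apply Proposition \ref{prop:twisted}, summing over $r$ first. The
$\lesssim1$ excluded primes lose only a factor $R^{1/2}$, and so are harmless. We
find that
\[
\sum_r\sum_h|C_h(r)|\lesssim
R^2\Big(1+\frac{R^{1/2}}{V^{3/2}}+\frac{R^{1/2}}{HV}\Big)\ll RP^{3/2}.
\]

Now use Cauchy's inequality in $r$ and the bound $\sum_k|(k,l)|^{1/2}\lesssim K$.
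Then \eqref{eq:unfold} becomes
\[
\int\Psi^*S\lesssim Q^{-2}K^{3/2}RP^{3/4}H^{-23/2}=Q^3P^{-43/4}\leq P^{-4.024}.
\]
Together with \eqref{eq:reduce}, this gives \eqref{eq:goal} in the remaining
range, provided that $\ve$ is small enough. The proofs of Proposition
\ref{prop:minor} and of Theorems \ref{thm:asymp} and \ref{thm:main} are complete.

\begin{rem}
With $22$ variables our two ranges no longer meet, even if the losses from dual
varieties are ignored. Direct Poisson summation then gives $Y^{25/2}P^{-26}$, which
is acceptable for $Y<P^{44/25}$. The argument of this section gives
$Q^{-1/2}H^{-11}$, which is acceptable only for $Y>P^{34/19}$. Proposition
\ref{prop:L2} would need to be strengthened as well.
\end{rem}

\end{document}
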